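\documentclass[12pt, a4paper]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks]{hyperref}

\setlist[enumerate]{label=\normalfont(\roman*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\divisor}{div}
\DeclareMathOperator{\length}{length}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
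\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frc}{\mathfrak{c}}
\newcommand{\frm}{\mathfrak{m}}

\begin{document}

\title{Boundedness of smoothable exceptional singularities via anticanonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}

Pinkham proved that a simple elliptic singularity can be smoothed only if its degree is at most nine, and Coughlan and Sano studied the same question for cones over $K3$ surfaces. We prove that such a bound exists in every dimension $n \geq 3$: a smoothable isolated exceptional singularity has multiplicity and embedding dimension bounded in terms of $n$. This covers all simple $K3$ singularities and all cones over Calabi-Yau manifolds, and no torus action is assumed. We also characterise the smoothable Calabi-Yau cones, and show that in each dimension they come from finitely many families of polarised manifolds. The proof finds a Fano variety with an anticanonical divisor inside a modification of the total space of the smoothing.

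\end{abstract}

The cones over elliptic curves were among the first singularities for which the smoothing problem was solved. Pinkham showed in~\cite{Pinkham} that the cone of degree $d$ is smoothable exactly when $d \leq 9$. The bound has a global origin. A smoothing can be chosen compatibly with the grading of the cone, its fibres then compactify to del Pezzo surfaces with the elliptic curve at infinity, and $d$ is the degree of these surfaces. A topological treatment through the Milnor fibre can be found in~\cite{LooijengaWahl}.

In higher dimensions the role of these cones is played by the log canonical singularities with just one divisor of log discrepancy zero. They include the cones over Calabi-Yau manifolds and the simple $K3$ singularities of~\cite{IshiiWatanabe}, and most of them are not cones. They belong to the following class, introduced by Shokurov in~\cite{Shokurov}. We work over $\CC$ and use the terminology of~\cite{KM}, except that $a(F; V, B)$ denotes the \emph{log} discrepancy of a divisor $F$. An \emph{lc place} is a divisor of log discrepancy zero, and a pair is \emph{$\epsilon$-lc} if all of its log discrepancies are at least $\epsilon$.

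\begin{dfn}

  A log canonical singularity $x \in V$ is \emph{exceptional} if every log canonical pair $(V,B)$ has at most one lc place whose centre contains $x$.

  A germ of a pair $x \in (V,B)$ of dimension $n \geq 2$ is \emph{simple} if it is log canonical and has exactly one lc place $E$, and the centre of $E$ is $x$. In this case we put $\fra_j = \{ f \in \cO_{V,x} : \ord_E f \geq j \}$ and
  \[ \gr_E \cO_{V,x} = \bigoplus_{j \geq 0} \fra_j / \fra_{j+1}, \qquad \vol (E) = \lim_{j \to \infty} \frac{n!}{j^n} \length (\cO_{V,x} / \fra_j). \]

\end{dfn}

An isolated exceptional singularity is either klt or simple with $B = 0$. In every dimension these singularities have unbounded multiplicity, as one sees by taking the cone over a fixed Calabi-Yau manifold with higher and higher polarisation. The higher dimensional form of Pinkham's theorem is the statement that this cannot happen among the smoothable ones, and this is what we prove.

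\begin{thm}[Corollary~\ref{Main}]

  For every $n \geq 3$ there is a constant $C(n)$ such that every smoothable isolated exceptional singularity of dimension $n$ has multiplicity and embedding dimension at most $C(n)$.

\end{thm}

Earlier results are of three kinds. For cones one can compute the graded pieces of $T^1$. Schlessinger used this in~\cite{Schlessinger} to obstruct smoothings when the base is fixed and the polarisation is sufficiently high. This gives no uniform bound, since polarised Calabi-Yau manifolds of a given dimension do not form a bounded family. Coughlan and Sano obtained the necessary vanishing for $K3$ surfaces of large genus, and proved in~\cite{CoughlanSano} that the cone over a general primitively polarised $K3$ surface of genus $g$ is smoothable exactly when $g \leq 10$ or $g = 12$. Secondly, hypersurface singularities are always smoothable, and the exceptional ones were studied through their weights in~\cite{Yonemura} and~\cite{IshiiProkhorov}. Thirdly, the main theorem of Han, Liu and Moraga in~\cite{HLM} bounds the exceptional singularities which are $\epsilon$-lc for a fixed $\epsilon > 0$. This last hypothesis fails for every simple singularity. We know of no earlier bound for Calabi-Yau cones of dimension four or more, or for arbitrary smoothable simple $K3$ singularities.

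In general there is no grading to work with, and even a cone may have deformations of positive weight. We replace the grading by a divisor over the total space of the deformation. This divisor turns out to be the analogue of Pinkham's del Pezzo surface.

\begin{thm}[Theorem~\ref{Structure}]

  Suppose that a simple pair $x \in (V,B)$ of dimension $n$ deforms to klt pairs. Then there is a projective plt pair $(S, D + \Theta)$ of dimension $n$, with $D$ an ample prime divisor and $K_S + D + \Theta \sim_\QQ 0$, such that
  \[ \gr_E \cO_{V,x} \cong \bigoplus_{j \geq 0} H^0 (S, jD) / H^0 (S, (j-1) D). \]

\end{thm}

The modification which produces $S$ turns the central fibre into a union of two components, a blow up of $V$ and the variety $S$, glued along $E = D$. Their sum is a principal divisor, so the conormal sheaf of $E$ on one side matches the normal sheaf of $D$ on the other. The uniqueness of the lc place passes across the double locus and makes $(S, D + \Theta)$ plt. The global ACC theorem of~\cite{HMX} and Birkar's boundedness theorem in~\cite{BAB} then bound $(S,D)$.

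Several of the tools are standard. We find $S$ by the tie-breaking construction of Koll\'ar components, as in~\cite{Xu}. Degenerating a klt singularity to the cone over such a component is the method of~\cite{LiXu} and~\cite{HLM}, and related degenerations of projective Calabi-Yau pairs to cones appear in~\cite{ABB}. What is new here is that smoothability alone bounds the polarisation of the cone.

For cones the construction can be reversed, and we obtain a criterion.

\begin{thm}[Theorem~\ref{Cones} and Corollary~\ref{FiniteCones}]

  Let $D$ be a Calabi-Yau manifold and $L$ an ample line bundle on $D$. The affine cone over $(D,L)$ is smoothable if and only if $D$ is an anticanonical divisor, with normal bundle $L$, on a Gorenstein canonical Fano variety all of whose singular points are smoothable. In each dimension such pairs $(D,L)$ lie in finitely many families.

\end{thm}

\subsubsection*{Comments on the hypotheses}

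Three limitations should be pointed out. The first is that some condition on the lc places is needed already for surfaces, where smoothable cusps and Wahl singularities have unbounded multiplicity. The second is that the singularities themselves do not form a bounded family. Only their associated graded rings do. We give examples of both phenomena at the end of the paper.

The third is that our constants come from general boundedness theorems and we do not compute them. The exception is the volume of a simple singularity with $K_V$ Cartier, which we identify with the degree of a canonical Fano variety.

The assumption $n \geq 3$ is used only to show that every smoothing is $\QQ$-Gorenstein. For $\QQ$-Gorenstein smoothings everything holds for $n = 2$ as well.

\section{From the total space to a Fano variety}

We start by fixing what we mean by a deformation. All germs are algebraic, and we replace them by smaller affine neighbourhoods without comment. Boundaries are effective $\QQ$-divisors.

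\begin{dfn}
\label{Deformation}

  A \emph{deformation} of $x \in (V,B)$ consists of a normal germ $x \in \cV$, a flat morphism $t: \cV \to \bbA^1$ whose scheme theoretic fibre over $0$ is $V$, and a boundary $\cB$ not containing $V$, such that $K_\cV + \cB$ is $\QQ$-Cartier and $\cB|_V = B$. We call it a \emph{klt deformation} if $(\cV, \cB)$ is klt away from $V$.

\end{dfn}

The total space is smooth along the smooth locus of $V$, so the restriction $\cB|_V$ makes sense and equals the different. We will use the following four facts repeatedly.

\begin{enumerate}[label=\normalfont(\Alph*)]
\item \emph{Adjunction and its inversion} (\cite{Kawakita},~\cite{KollarSing} Theorem 4.9). A pair $(X, S + \Gamma)$, with $S$ a reduced divisor having no component in common with $\Gamma$, is plt near $S$ if and only if the pair given by the different on the normalisation of $S$ is klt. It is log canonical near $S$ if and only if that pair is log canonical. In the plt case $S$ is normal.
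\item \emph{Depth} (\cite{KM} Corollary 5.25). If $(X, \Gamma)$ is klt and $M$ is a $\QQ$-Cartier Weil divisor, then $\cO_X (M)$ is Cohen-Macaulay.
\item \emph{Kawamata-Viehweg vanishing}. If moreover $f: X \to Z$ is projective and $M - (K_X + \Gamma)$ is $f$-ample, then $R^i f_* \cO_X (M) = 0$ for $i > 0$.
\item \emph{Two branches in codimension two} (from the classification of surface pairs, \cite{KM} Theorem 4.15). Let $(X, S_1 + S_2 + \Gamma)$ be log canonical, with $S_1$ and $S_2$ distinct prime divisors. At a general point of a codimension two component of $S_1 \cap S_2$ the divisor $\Gamma$ is absent, and $(X, S_1 + S_2)$ is analytically the product of a smooth germ and $(\bbA^2, \{ y_1 y_2 = 0 \}) / \mu_r$, where $\mu_r$ acts diagonally and freely away from the origin.
\end{enumerate}

The first of these tells us where the lc places of the total space lie.

\begin{lem}
\label{Places}

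  Let $(\cV, \cB)$ be a deformation of a simple pair $x \in (V,B)$. Then $(\cV, V + \cB)$ is log canonical. If the deformation is klt then $(\cV, \cB)$ is klt, the pair $(\cV, V + \cB)$ has an lc place other than $V$, and every such place has centre $x$.

\end{lem}

\begin{proof}

  By (A) the pair $(\cV, V + \cB)$ is log canonical, is plt along $V \setminus \{x\}$, and is not plt at $x$. If the deformation is klt then the centre of each of its lc places lies in $V$, and so is either $V$ or $x$. Removing the Cartier divisor $V$ from the boundary makes the log discrepancies of all these places positive.

\end{proof}

We need to extract one divisor at a time. This is a well known consequence of~\cite{BCHM}.

\begin{lem}
\label{Extraction}

  Let $(X, \Gamma)$ be klt and let $F$ be an exceptional divisor over $X$ with $a(F; X, \Gamma) < 1$. Then there is a projective birational morphism $Y \to X$ from a normal variety, whose exceptional locus is $F$, such that $-F$ is $\QQ$-Cartier and relatively ample.

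\end{lem}

\begin{proof}

  By~\cite{BCHM} Corollary 1.4.3 there is a $\QQ$-factorial model $Y_1 \to X$ whose only exceptional divisor is $F$. Let $\Gamma_1$ be the crepant pullback of $\Gamma$. For small rational $c > 0$ the divisor $\Gamma_1 - cF$ is a klt boundary, and by~\cite{BCHM} Theorem 1.2 this pair has a canonical model $Y$ over $X$. The pushforward of $-F$ to $Y$ is relatively ample. If $F$ were contracted we would have $Y = X$, and the log discrepancy of $F$ would drop by $c$ on passing to the canonical model, which is impossible. So $F$ is a divisor on $Y$, and as $-F$ is relatively ample it contains every contracted curve.

\end{proof}

We now choose the divisor. For the rest of this section $(\cV, \cB)$ is a klt deformation of a simple pair $x \in (V,B)$ of dimension $n$, and a prime denotes a strict transform.

\begin{lem}
\label{Model}

  After a base change $t = s^m$, which does not change the set of coefficients of $\cB$, there is a projective birational morphism $\pi: \cY \to \cV$ from a normal variety with the following properties:

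  \begin{enumerate}
  \item The fibre $S = \pi^{-1} (x)$ is a prime divisor, $\pi$ is an isomorphism away from $S$, and $-S$ is $\QQ$-Cartier and $\pi$-ample.
  \item We have $K_\cY + S + V' + \cB' = \pi^* (K_\cV + V + \cB)$, and $(\cY, S + \cB')$ is plt.
  \item The divisor of $t$ on $\cY$ is $S + V'$.
  \end{enumerate}

\end{lem}

\begin{proof}

  Take a log resolution $\mu: \cZ \to \cV$ of $(\cV, V + \cB)$ given by blowing up an ideal cosupported in codimension at least two. There is then an effective exceptional $\QQ$-divisor $G$ with $-G$ relatively ample. Let $F_1, \ldots, F_k$ be the exceptional divisors of $\mu$ which are lc places of $(\cV, V + \cB)$. By Lemma~\ref{Places} there is at least one, and they all have centre $x$. Put $m_i = \ord_{F_i} t > 0$ and let $g_i$ be the coefficient of $F_i$ in $G$. After perturbing and rescaling $G$ and renumbering we may assume that $g_1 = m_1$ and $g_i < m_i$ for $i > 1$.

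  Choose a general effective $G_1 \sim_\QQ -G$. Then $H = \mu_* G_1$ is $\QQ$-Cartier and $\mu^* H = G + G_1$. For a small rational $\eta > 0$ put
  \[ \Gamma = \cB + (1 - \eta) V + \eta H. \]
  We have $a(F_i; \cV, \Gamma) = \eta (m_i - g_i)$ and $a(V; \cV, \Gamma) = \eta$, and all other divisors on $\cZ$ have positive log discrepancy. As $\mu$ is a log resolution of $(\cV, \Gamma)$, this pair is log canonical and $F_1$ is its only lc place.

  Apply Lemma~\ref{Extraction} to the klt pair $(\cV, \cB + (1 - \eta) V)$ and the divisor $S = F_1$. This gives (i) and the equality in (ii). The crepant pullback $(\cY, S + \Gamma')$ of $(\cV, \Gamma)$ has $S$ as its only lc place. The divisor $\Gamma' - \cB'$ is effective and $\QQ$-Cartier, because $V$, $H$ and $S$ are $\QQ$-Cartier. So $S$ is also the only lc place of $(\cY, S + \cB')$, which completes (ii).

  At this point the divisor of $t$ is $mS + V'$ with $m = m_1$. Let $\tilde{\cV} = \{ s^m = t \} \subset \cV \times \bbA^1$. It is \'etale over $\cV$ away from the Cartier divisor $\{ s = 0 \}$, which is isomorphic to $V$. Hence it is normal, and with the pullback $\tilde{\cB}$ of $\cB$ it is a klt deformation of $(V,B)$. Let $\rho: \tilde{\cY} \to \cY$ be the normalisation of $\cY$ in the function field of $\tilde{\cV}$. In codimension one $\rho$ is totally ramified over $V'$ and unramified elsewhere. So $\tilde{S} = \rho^* S$ is reduced, the divisor of $s$ is $\tilde{S} + \tilde{V}'$, the equality in (ii) pulls back, and
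  \[ K_{\tilde{\cY}} + \tilde{S} + \tilde{\cB}' = \rho^* \left( K_\cY + S + \cB' + (1 - \tfrac{1}{m}) V' \right). \]
  The boundary on the right is a convex combination of $S + \cB'$, with positive weight, and the log canonical boundary $S + V' + \cB'$. It is therefore plt, and so is the pair on the left by~\cite{KM} Proposition 5.20. In particular $\tilde{S}$ is normal. It is also connected, being the fibre of $\tilde{\cY} \to \tilde{\cV}$ over $x$, so it is prime. Thus $\tilde{\cY} \to \tilde{\cV}$ has all three properties.

\end{proof}

We fix such a model. By (ii) and (iii) we have $K_\cY + \cB' = \pi^* (K_\cV + \cB)$, so $(\cY, \cB')$ is klt and (B) and (C) apply on $\cY$. The next lemma is the only point in the construction where the uniqueness of $E$ is used.

\begin{lem}
\label{DoubleLocus}

  The divisors $S$ and $V'$ are normal. Their intersection $D$ is irreducible, and as a divisor on $V'$ it is $E$. There is an integer $r \geq 1$ such that $rS$ and $rV'$ are Cartier at the generic point of $D$ and
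  \[ rS|_{V'} = D, \qquad rV'|_S = D. \]
  Write $\Diff_S (V' + \cB') = D + \Theta$. Then $D$ is $\QQ$-Cartier and ample on $S$, it is the only lc place of the log canonical pair $(S, D + \Theta)$, and $K_S + D + \Theta \sim_\QQ 0$. Each coefficient of $\Theta$ is a finite sum of coefficients of $\cB$.

\end{lem}

\begin{proof}

  The divisor $S$ is normal by (A). The intersection $S \cap V'$ is the fibre of $V' \to V$ over $x$. It is non-empty, and it has pure codimension two in $\cY$ because $S$ is $\QQ$-Cartier. Let $D$ be one of its components and take the local model (D) at a general point of $D$. In this model $S$ and $V'$ are smooth, the divisors $rS$ and $rV'$ are cut out by $y_1^r$ and $y_2^r$, and each restricts to $D$ on the other component. Moreover $D$ has coefficient one in both differents.

  It follows that $V'$ is regular in codimension one. The sheaf $\cO_{V'} = \cO_\cY / \cO_\cY (-V')$ is Cohen-Macaulay by (B), so $V'$ is normal. Now $(V', \Diff_{V'} (S + \cB'))$ is the crepant pullback of $(V,B)$, so every component of $S \cap V'$ is an lc place of $(V,B)$. Hence there is just one component, it is $E$, and this pair on $V'$ is plt. By (A) the variety $D$ is normal, and adjunction from $V'$ gives a klt pair $(D, \Delta_D)$.

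  Adjunction from $S$ gives the same boundary on $D$. Indeed, for $N$ even and sufficiently divisible let $\omega$ be the pullback to $\cY$ of a generator of $\cO_\cV (N (K_\cV + V + \cB))$. Each of the two boundaries is $-1/N$ times the divisor of an iterated Poincar\'e residue of $\omega$ on $D$. In the local model
  \[ \omega = g \cdot \left( \frac{dy_1}{y_1} \wedge \frac{dy_2}{y_2} \wedge dz \right)^{\otimes N}, \]
  where $dz$ is a volume form on the smooth factor. Taking the residues in either order gives $r^{-N} g|_D \, dz^{\otimes N}$.

  We conclude from (A) that $(S, D + \Theta)$ is plt near $D$. Away from $D$ it agrees with $(S, \Diff_S (\cB'))$, which is klt by Lemma~\ref{Model} (ii). So $D$ is its only lc place. The divisor $K_S + D + \Theta$ is the restriction to $S$ of a pullback from $\cV$, so it is $\QQ$-linearly trivial. The divisor $D = rV'|_S \sim_\QQ -rS|_S$ is $\QQ$-Cartier and ample. Finally $S$ is the Cartier divisor $\{ t = 0 \}$ away from $D$, so $\cY$ is smooth at the codimension one points of $S \setminus D$ and $\Theta = \cB'|_S$.

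\end{proof}

It is convenient to give this structure a name.

\begin{dfn}

  An \emph{anticanonical pair} is a projective log canonical pair $(S, D + \Theta)$ with $K_S + D + \Theta \sim_\QQ 0$, where $D$ is an ample $\QQ$-Cartier prime divisor and is the only lc place. We attach to it the graded ring
  \[ A(S,D) = \bigoplus_{j \geq 0} H^0 (S, jD) / H^0 (S, (j-1) D). \]

\end{dfn}

Equivalently $A(S,D)$ is the quotient of the section ring $\bigoplus_{j \geq 0} H^0 (S, jD)$ by the degree one element $\sigma$ which cuts out $D$. We can now compare the two components of the central fibre.

\begin{thm}
\label{Structure}

  Let $(\cV, \cB)$ be a klt deformation of a simple pair $x \in (V,B)$ of dimension $n$. Then there is an anticanonical pair $(S, D + \Theta)$ of dimension $n$, in which each coefficient of $\Theta$ is a finite sum of coefficients of $\cB$, and an isomorphism of graded rings
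  \[ \gr_E \cO_{V,x} \cong A(S,D). \]
  In particular $\length (\cO_{V,x} / \fra_{j+1}) = h^0 (S, jD)$ for $j \geq 0$, and $\vol (E) = D^n$.

\end{thm}

\begin{proof}

  We use the pair of Lemma~\ref{DoubleLocus}. We first compute the graded ring of the total space, and then divide by $t$.

  For $k \geq 0$ let $\frb_k \subset \cO_{\cV, x}$ be the ideal of functions with $\ord_S \geq k$, and let $\cQ_k = \cO_\cY (-kS) / \cO_\cY (-(k+1) S)$. By (C) we have $R^1 \pi_* \cO_\cY (-(k+1) S) = 0$, so $\frb_k / \frb_{k+1} = H^0 (S, \cQ_k)$. By (B) the sheaf $\cQ_k$ is a Cohen-Macaulay $\cO_S$-module of rank one, so it is determined by its stalks in codimension one. The map
  \[ f \mapsto (f / t^k)|_S \]
  embeds it in the function field of $S$, compatibly with products. Away from $D$ the image is $\cO_S$.

  At the generic point of $D$ write $t^r = uv$, where $u$ and $v$ are equations for $rS$ and $rV'$. Then $v|_S$ and $u|_{V'}$ are uniformisers along $D$. If $f$ is a section of $\cO_\cY (-kS)$ then $(f / t^k)^r v^k = f^r / u^k$ is regular, so $(f / t^k)|_S$ has a pole of order at most $\lfloor k/r \rfloor$ along $D$. This order is attained by $f = t^k v^{- \lfloor k/r \rfloor}$. We have shown that
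  \[ \frb_k / \frb_{k+1} \cong H^0 (S, \lfloor k/r \rfloor D), \]
  and that multiplication by $t$ corresponds to the natural inclusions between these spaces.

  Let $\frc_k$ be the image of $\frb_k$ in $\cO_{V,x} = \cO_{\cV, x} / (t)$. As $\ord_S t = 1$ we have $(t) \cap \frb_k = t \frb_{k-1}$ for $k \geq 1$, and so
  \[ \frc_k / \frc_{k+1} \cong H^0 (S, \lfloor k/r \rfloor D) / H^0 (S, \lfloor (k-1)/r \rfloor D). \]
  This also holds for $k = 0$, because $H^0 (S, -D) = 0$. The right hand side vanishes unless $r$ divides $k$, and for $k = rj$ it is $A(S,D)_j$.

  It remains to see that $\frc_{rj} = \fra_j$. Take $f \in \frb_{rj}$ and write $f = u^j g$ with $g$ regular at the generic point of $D$. Then $\ord_E (f|_V) \geq j$, with equality exactly when $g$ does not vanish on $D$. Since $f / t^{rj} = g / v^j$, this happens exactly when the class of $f$ in $A(S,D)_j$ is non-zero. So $\frc_{rj} \subset \fra_j$, which implies $\bigcap_j \frc_{rj} = 0$, and every element of $\frc_{rj} \setminus \frc_{r(j+1)}$ has order exactly $j$ along $E$. The two filtrations therefore agree.

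\end{proof}

\section{Boundedness of anticanonical pairs}

We now show that the rings $A(S,D)$ are bounded, and transfer the bounds to $V$. The klt singularities need a further argument, and it is for their sake that we have allowed a boundary throughout.

\subsection{Uniform generation}

Fix $n$ and a set $I \subset [0,1]$ satisfying the descending chain condition (DCC). In the next three statements $(S, D + \Theta)$ is any anticanonical pair of dimension $n$ with the coefficients of $\Theta$ in $I$, and all constants depend only on $n$ and $I$. We use four boundedness results.

\begin{enumerate}[label=\normalfont(\Alph*), start=5]
\item \emph{Global ACC} (\cite{HMX} Theorem 1.5). Among projective log canonical pairs $(X, \Delta)$ of fixed dimension with $K_X + \Delta \equiv 0$ and coefficients in a fixed DCC set, only finitely many coefficients occur.
\item \emph{Boundedness of Fano varieties} (\cite{BAB} Theorem 1.1). For fixed $\epsilon > 0$, the projective varieties $X$ of fixed dimension which carry an $\epsilon$-lc boundary $\Delta$ with $-(K_X + \Delta)$ nef and big form a bounded family.
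\item \emph{Cartier indices} (\cite{Complements} Lemma 2.24). If $X$ is projective and klt, $M$ is a reduced $\QQ$-Cartier divisor, and $(X,M)$ lies in a fixed bounded family, then the Cartier indices of $K_X$ and $M$ are bounded.
\item \emph{Effective base point freeness} (\cite{KollarBPF}). If $(X, \Delta)$ is projective and klt, $M$ is a nef Cartier divisor and $M - (K_X + \Delta)$ is nef and big, then a multiple of $M$ depending only on $\dim X$ is base point free.
\end{enumerate}

The first step is a gap for log discrepancies. The argument is that of~\cite{Complements} Lemma 2.48.

\begin{lem}
\label{Gap}

  There is an $\epsilon > 0$ such that $(S, \Theta)$ is $\epsilon$-lc.

\end{lem}

\begin{proof}

  As $D$ is effective and $\QQ$-Cartier and $a(D; S, \Theta) = 1$, it is enough to bound $a(F; S, D + \Theta)$ from below for $F \neq D$. These numbers are positive. If there is no bound, we can find anticanonical pairs $(S_i, D_i + \Theta_i)$ and divisors $F_i$ whose log discrepancies $a_i < 1$ decrease strictly to zero. When $F_i$ is exceptional we extract it by applying Lemma~\ref{Extraction} to $(S_i, (1 - \eta) D_i + \Theta_i)$ with $\eta$ small, and take the crepant pullback of $D_i + \Theta_i$. In either case we get a numerically trivial projective log canonical pair in which $F_i$ has coefficient $1 - a_i$. All the coefficients lie in the DCC set $I \cup \{1\} \cup \{ 1 - a_i \}_i$, which contradicts (E).

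\end{proof}

\begin{lem}
\label{Free}

  There are positive integers $c$ and $q$ such that $D^n \leq c$ and $qD$ is Cartier and base point free.

\end{lem}

\begin{proof}

  Let $S_1 \to S$ be a small $\QQ$-factorialisation, and $D_1$ and $\Theta_1$ the strict transforms. The pair $(S_1, \Theta_1)$ is $\epsilon$-lc and $-(K_{S_1} + \Theta_1) \equiv D_1$ is nef and big. By (F) there is a very ample divisor $M$ on $S_1$ with $M^n$ bounded. Adjunction on a general curve section gives
  \[ D_1 \cdot M^{n-1} \leq -K_{S_1} \cdot M^{n-1} \leq (n-1) M^n + 2. \]
  So the pairs $(S_1, D_1)$ form a bounded family, and the Khovanskii-Teissier inequality $D_1^n \, (M^n)^{n-1} \leq (D_1 \cdot M^{n-1})^n$ bounds $D^n = D_1^n$. By (G) and (H) a fixed multiple $qD_1$ is Cartier and base point free. Every member of $|qD_1|$ is the pullback of a member of $|qD|$. Hence each point of $S$ is avoided by some member of $|qD|$, and so $qD$ is Cartier and base point free.

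\end{proof}

\begin{lem}
\label{Generation}

  Put $w = (n+1) q$. The algebra $A(S,D)$ is generated by at most $w^n c + n$ homogeneous elements, each of degree at most $w$. Only finitely many Hilbert functions occur.

\end{lem}

\begin{proof}

  Since $jD - (K_S + \Theta) \equiv (j+1) D$, fact (C) gives $H^i (S, jD) = 0$ for $i > 0$ and $j \geq 0$. For $j \geq nq$ the sheaf $\cO_S (jD)$ is therefore $0$-regular with respect to the ample and globally generated line bundle $\cO_S (qD)$. By Mumford's theorem (\cite{Lazarsfeld} Theorem 1.8.5) the multiplication map
  \[ H^0 (S, jD) \otimes H^0 (S, qD) \to H^0 (S, (j+q) D) \]
  is surjective for these $j$. So the section ring of $D$ is generated in degrees at most $w$, and so is its quotient $A(S,D)$. The total dimension of $A(S,D)$ in these degrees is $h^0 (S, wD)$. This is at most $w^n D^n + n$, because $|wD|$ maps $S$ finitely onto a non-degenerate variety of degree at most $w^n D^n$.

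  On each residue class modulo $q$ the function $h^0 (S, jD) = \chi (S, \cO_S (jD))$ of $j \geq 0$ is a polynomial of degree $n$. It is determined by its $n+1$ values with $j < w$, and these are bounded non-negative integers.

\end{proof}

Combining this with the first section gives the bound for simple pairs. The singularities need not be isolated here, and the nearby fibres may have arbitrary klt singularities.

\begin{thm}
\label{SimpleBounded}

  Fix $n \geq 2$ and a DCC set $I \subset [0,1]$. Consider the simple pairs $x \in (V,B)$ of dimension $n$ which have a klt deformation with the coefficients of $\cB$ in $I$. Then:

  \begin{enumerate}
  \item The volume $\vol (E)$ takes finitely many values.
  \item The embedding dimension and the multiplicity of $V$ at $x$ are bounded.
  \item The cones $\Spec \gr_E \cO_{V,x}$, with their gradings, lie in a bounded family.
  \end{enumerate}

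\end{thm}

\begin{proof}

  The finite sums of elements of $I$ which lie in $[0,1]$ again form a DCC set. So Lemma~\ref{Generation} applies to the pair given by Theorem~\ref{Structure}. The volume is determined by the Hilbert function, which proves (i). The ring $\gr_E \cO_{V,x}$ is a quotient of one of finitely many positively graded polynomial rings, with one of finitely many Hilbert functions. Such quotients are parametrised by a projective scheme by~\cite{HaimanSturmfels}, which proves (iii).

  For (ii) let $\frm = \fra_1$ be the maximal ideal, and lift the generators of Lemma~\ref{Generation} to elements $f_1, \ldots, f_e$ of $\frm$. By Lemma~\ref{DoubleLocus} the divisor $-E$ is ample for $V' \to V$, so $\bigoplus \fra_j$ is a finitely generated $\cO_{V,x}$-algebra. Hence any given power of $\frm$ contains $\fra_l$ for large $l$.

  Modulo $\fra_{j+1}$, every element of $\fra_j$ is a polynomial in the $f_i$ which is weighted homogeneous of degree $j$. Applying this repeatedly gives $\frm = (f_1, \ldots, f_e) + \frm^2$, so the embedding dimension is at most $e$. A monomial of weighted degree at least $wk$ has at least $k$ factors, so the same argument gives $\fra_{wk} \subset \frm^k$. Comparing lengths, the multiplicity is at most $w^n \vol (E) \leq w^n c$.

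\end{proof}

\subsection{The klt case}

A klt singularity has no lc place, and the trivial family is a klt deformation of it. We create an lc place by adding a boundary, and in exchange we ask for a bound on the singularities of the nearby fibres.

\begin{dfn}

  A \emph{Koll\'ar component} of a klt singularity $x \in V$ is a prime divisor $E$ for which there is a projective birational morphism $p: V' \to V$, an isomorphism over $V \setminus \{x\}$, such that $E = p^{-1} (x)$, $-E$ is $p$-ample and $(V', E)$ is plt. We say that it is \emph{$\delta$-lc} if $(E, \Diff_E (0))$ is.

\end{dfn}

The boundary is obtained by lifting a complement from $E$, following~\cite{ProkhorovShokurov}.

\begin{lem}
\label{Complement}

  Given $n \geq 2$ and $\delta > 0$ there is an integer $N$ with the following property. Let $E$ be a $\delta$-lc Koll\'ar component of a klt singularity $x \in V$ of dimension $n$, and put $\Delta = \Diff_E (0)$. Then $N (K_E + \Delta)$ is Cartier, and there is a boundary $B$ such that $(V,B)$ is simple with lc place $E$ and $N (K_V + B) \sim 0$.

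\end{lem}

\begin{proof}

  We have $K_{V'} + E = p^* K_V + aE$ with $a = a(E; V, 0) > 0$. So $-(K_{V'} + E)$ is $p$-ample and $-(K_E + \Delta)$ is ample. The non-zero coefficients of $\Delta$ have the form $1 - 1/r$ with $2 \leq r \leq 1/\delta$, where $V'$ has a transverse cyclic quotient singularity of order $r$ along the corresponding divisor of $E$. As in the proof of Lemma~\ref{Free}, fact (F) bounds a small $\QQ$-factorialisation of $E$ together with the support of $\Delta$. Then (G) and (H) give an $N \geq 2$, depending only on $n$ and $\delta$ and divisible by all these $r$, such that $-N (K_E + \Delta)$ is Cartier and base point free. For a general member $G$ of this linear system the pair $(E, \Delta + G/N)$ is klt.

  Put $M = -N (K_{V'} + E)$. It is Cartier at the codimension one points of $E$, so by (B) there is an exact sequence
  \[ 0 \to \cO_{V'} (M - E) \to \cO_{V'} (M) \to \cO_E (-N (K_E + \Delta)) \to 0. \]
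  The divisor $M - E - K_{V'} = -(N+1)(K_{V'} + E)$ is $p$-ample, so by (C) the divisor $G$ lifts to a member $G'$ of $|M|$. By (A) the pair $(V', E + G'/N)$ has no lc place other than $E$ near $E$. We take $B = p_* G' / N$.

\end{proof}

\begin{thm}
\label{KltBounded}

  Given $n \geq 2$ and $\delta, \epsilon > 0$ there is an $\epsilon' > 0$ with the following property. Let $x \in V$ be a klt singularity of dimension $n$ with a $\delta$-lc Koll\'ar component. Suppose that $(V,0)$ has a deformation $(\cV, 0)$ such that $\cV \setminus V$ is $\epsilon$-lc. Then $V$ is $\epsilon'$-lc. Moreover its multiplicity and embedding dimension are bounded in terms of $n$, $\delta$ and $\epsilon$.

\end{thm}

\begin{proof}

  Take $E$, $N$ and $B$ as in Lemma~\ref{Complement}. For $F \neq E$ the number $a(F; V, B)$ is a positive multiple of $1/N$, so
  \begin{equation} \label{OtherDivisors} a(F; V, 0) \geq a(F; V', E) \geq a(F; V, B) \geq 1/N. \end{equation}
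  For the first statement we therefore only have to bound $a = a(E; V, 0)$ from below.

  The total space $\cV$ is klt by (A), so $\cO_\cV (-N K_\cV)$ is Cohen-Macaulay by (B). Its restriction to the Cartier divisor $V$ is then reflexive, and hence equals $\cO_V (-N K_V)$. Lift the section defining $NB$ to $\cV$, and let $\cB$ be $1/N$ times its divisor. This gives a deformation of $(V,B)$. By Lemma~\ref{Places} the pair $(\cV, V + \cB)$ is log canonical, so the coefficients of $\cB$ lie in $\{ 0, 1/N, \ldots, 1 \}$. There are two cases.

  Suppose first that this is a klt deformation. Then Theorem~\ref{SimpleBounded} bounds $\vol (E) = (-E|_E)^{n-1}$ from above. On the other hand
  \[ a^{n-1} \vol (E) = (-K_E - \Delta)^{n-1} \geq N^{1-n}, \]
  and so $a$ is bounded from below.

  Otherwise $(\cV, \cB)$ has an lc place $F$ whose centre contains $x$ and is not contained in $V$. We have $a(F; \cV, 0) \geq \epsilon$ by assumption. The divisor $F$ is exceptional, since a component of $\cB$ of coefficient one through $x$ would give such a component of $B$. Extract $F$ by applying Lemma~\ref{Extraction} to $(\cV, (1 - \eta) \cB)$ with $\eta$ small, and call the resulting morphism $\pi: \cY \to \cV$. The strict transform $W$ of $V$ equals $\pi^* V$, so it is Cartier, and it meets $F$. Apply (D) to the log canonical pair $(\cY, F + W + \cB')$ along a component of $F \cap W$. As $W$ is Cartier we have $r = 1$, so $\cY$ is smooth and $F + W$ has normal crossings at its general point. This component is an lc place of $(V,B)$, so it is $E$. Restricting the equality
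  \[ K_\cY + W + (1 - a(F; \cV, 0)) F = \pi^* (K_\cV + V) \]
  to $W$ at the generic point of $E$ gives $a = a(F; \cV, 0) \geq \epsilon$.

  For the last statement we use the main theorem of~\cite{HLM}. For fixed $\epsilon', \delta' > 0$ it states that the $\epsilon'$-lc singularities of dimension $n$ with a Koll\'ar component satisfying $a(F; V', E) > \delta'$ for all exceptional $F$ over $V'$ admit flat degenerations to members of one bounded family of singularities. It applies to $V$ by~\eqref{OtherDivisors}. Neither multiplicity nor embedding dimension can decrease under such a degeneration.

\end{proof}

We can now prove the theorem stated in the introduction. Here a smoothing is any flat deformation with smooth general fibre.

\begin{cor}
\label{Main}

  For every $n \geq 3$ there is a constant $C(n)$ such that every smoothable isolated exceptional singularity $x \in V$ of dimension $n$ has multiplicity and embedding dimension at most $C(n)$.

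\end{cor}

\begin{proof}

  If $V$ is not klt then $(V,0)$ is simple. If $V$ is klt it has a Koll\'ar component $E$ by~\cite{Xu} Lemma 1. By the boundedness of local complements,~\cite{Complements} Theorem 1.8, there are an integer $N_0$ depending only on $n$ and a boundary $B'$ such that $(V', E + B')$ is log canonical and $N_0 (K_{V'} + E + B') \sim 0$ over a neighbourhood of $x$. As $V$ is exceptional this pair is plt. Its restriction to $E$ is then klt with index dividing $N_0$, and so $E$ is a $(1/N_0)$-lc Koll\'ar component.

  Both of these alternatives, and the conclusion, are unchanged on passing to an \'etale neighbourhood of $x$. The versal deformation of an isolated singularity is algebraic by~\cite{Elkik}, so we may take the smoothing to be an algebraic family $t: \cV \to \bbA^1$. Its total space is normal and is smooth away from $x$.

  By~\cite{BhattDeJong} Theorem 0.1, for a normal excellent local $\QQ$-algebra $R$ of dimension at least four and a non-zero $t$ in its maximal ideal with $R/(t)$ of depth at least two, restriction is injective on the Picard groups of the punctured spectra. A multiple of $K_\cV$ restricts trivially to $V \setminus \{x\}$, so $K_\cV$ is $\QQ$-Cartier. Thus $(\cV, 0)$ is a deformation in the sense of Definition~\ref{Deformation}. We conclude by Theorem~\ref{SimpleBounded} in the first case, and by Theorem~\ref{KltBounded} with $\epsilon = 1$ in the second.

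\end{proof}

\section{Smoothing Calabi-Yau cones}

We return to the setting of Pinkham's theorem. A cone is its own associated graded ring, so Theorem~\ref{Structure} describes the singularity itself.

\subsection{Sweeping out the cone}

In this subsection a \emph{Calabi-Yau manifold} is a connected projective manifold $D$ of dimension $n - 1 \geq 1$ with trivial canonical bundle and $H^i (D, \cO_D) = 0$ for $0 < i < n-1$. For an ample line bundle $L$ on $D$ the cone
\[ C(D,L) = \Spec \bigoplus_{j \geq 0} H^0 (D, L^j) \]
is Gorenstein and simple at its vertex, and its lc place is the valuation given by the grading (see~\cite{KollarSing} section 3.1).

\begin{thm}
\label{Cones}

  The vertex of $C(D,L)$ is smoothable if and only if there is a Fano variety $S$ with Gorenstein canonical singularities and an embedding of $D$ as a member of $|-K_S|$ such that:

  \begin{enumerate}
  \item The normal bundle $\cO_S (D)|_D$ is isomorphic to $L$.
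  \item Every singular point of $S$ is smoothable.
  \end{enumerate}

\end{thm}

\noindent Such an $S$ is smooth along the ample Cartier divisor $D$, so it has only finitely many singular points.

\begin{proof}

  Suppose that the vertex is smoothable. As before we may take the smoothing $\cV$ to be algebraic. It is Gorenstein because its central fibre is, so $(\cV, 0)$ is a klt deformation. The first section gives a model $\cY$ and an anticanonical pair, which we write $(S, D_S)$ for the moment, with
  \[ A(S, D_S) \cong \bigoplus_{j \geq 0} H^0 (D, L^j). \]
  Taking $\Proj$ identifies $D_S$ with $D$. Let $y \in D$. For every large $j$ there is a section of $L^j$ which does not vanish at $y$. It lifts to a member of $|jD_S|$ which avoids $y$, so $jD_S$ is Cartier at $y$. Applying this to two consecutive values of $j$ shows that $D_S$ is Cartier. Both $\cO_S (D)|_D$ and $L$ are now the twisting sheaf of $\Proj A(S,D)$, which is (i).

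  By Lemma~\ref{Model} (iii) the morphism $t: \cY \setminus V' \to \bbA^1$ has central fibre $S \setminus D$, and its nearby fibres are those of $\cV$. This proves (ii). We have $K_\cY = \pi^* K_\cV$, so $\cY$ is Gorenstein, and hence so is the Cartier divisor $S \setminus D$. Thus $S$ is Gorenstein and klt, and so canonical, and $-K_S \sim_\QQ D$ is ample. The Picard group of a klt Fano variety is torsion free, so $D \in |-K_S|$.

  The converse uses Pinkham's construction of sweeping out the cone. Given $S$, let $R = \bigoplus_{j \geq 0} H^0 (S, jD)$ and let $\sigma \in R_1$ be the equation of $D$. Since $H^1 (S, jD) = 0$ for $j \geq 0$, the flat morphism $\sigma: \Spec R \to \bbA^1$ has central fibre $C(D,L)$. Its other fibres are isomorphic to $S \setminus D$, and because of the grading their singular points tend to the vertex as $\sigma$ tends to zero. By openness of versality,~\cite{Pourcin}, the versal deformation of the vertex induces a versal deformation of the union of the singular germs of each nearby fibre. By (ii) these fibres are therefore limits of smooth fibres of the versal family, and hence so is the vertex.

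\end{proof}

The first half of the proof shows that a smoothable Calabi-Yau cone has a deformation of negative weight to canonical singularities. This is special to the Calabi-Yau case in the sense that for other bases smoothings of the affine cone need not be visible projectively, as examples in~\cite{CoughlanSano} show.

\begin{cor}
\label{FiniteCones}

  In each dimension, the polarised Calabi-Yau manifolds $(D,L)$ whose cone is smoothable lie in finitely many families.

\end{cor}

\begin{proof}

  The degree $L^{n-1} = \vol (E)$ is bounded by Theorem~\ref{SimpleBounded}, and $K_D$ is trivial. Polarised manifolds of dimension $n-1$ with $L^{n-1}$ and $K_D \cdot L^{n-2}$ bounded form a bounded family by~\cite{KollarMatsusaka}.

\end{proof}

\subsection{Sharp bounds and examples}

When the canonical class is Cartier, the bound on the volume can be read off from the theory of Fano varieties. This does not require the singularity to be a cone.

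\begin{cor}
\label{Degree}

  Let $x \in (V,0)$ be a simple singularity of dimension $n$ with $K_V$ Cartier which has a klt deformation. Then $\vol (E) = (-K_S)^n$ for some Fano variety $S$ of dimension $n$ with canonical singularities.

\end{cor}

\begin{proof}

  By (B) the sheaf $\cO_\cV (K_\cV)$ restricts to $\cO_V (K_V)$, so it is invertible by Nakayama's lemma. Hence $K_\cY + S + V' \sim 0$, and taking the residue of a generator along $S$ gives $K_S + D \sim 0$. The log discrepancies of $(S,D)$ are then integers, and they are positive for all divisors other than $D$. So $S$ is canonical, and $\vol (E) = D^n = (-K_S)^n$ by Theorem~\ref{Structure}.

\end{proof}

\begin{eg}

  For $n = 2$ this is Pinkham's bound $d \leq 9$. For $n = 3$, a canonical Fano threefold has degree at most $72$ by~\cite{JZZ}. So a simple $K3$ singularity which deforms to canonical singularities, and in particular a smoothable one, has $\vol (E) \leq 72$. For deformations to canonical singularities this is sharp. Take a smooth sextic $D$ in $S = \PP (1,1,1,3)$ and $L = \cO_D (6)$, so that $L^2 = 72$, and sweep out the cone.

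  In any dimension Theorem~\ref{Cones} applies to a smooth hypersurface of degree $n+1$ in $S = \PP^n$. The resulting cone is smoothable and has multiplicity $(n+1)^n$, so $C(n) \geq (n+1)^n$.

\end{eg}

The last two examples show that the statements above cannot be strengthened in the two most obvious ways.

\begin{eg}

  Let $f (x_0, \ldots, x_3)$ define a quartic surface whose only singularity is a node at $[1:0:0:0]$, and for $k \geq 5$ let $V_k = \{ f + x_0^k = 0 \} \subset \bbA^4$. This is an isolated hypersurface singularity, so it is smoothable. The exceptional divisor of the blow up of the origin is the nodal quartic and has log discrepancy zero, so $V_k$ is simple by (A). The graded ring is $\CC [x_0, \ldots, x_3] / (f)$ for every $k$, while the Milnor number of $V_k$ tends to infinity because $f$ has a line of critical points. So in Theorem~\ref{SimpleBounded} (iii) one cannot replace the cones by the singularities themselves.

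\end{eg}

\begin{eg}

  By~\cite{GHK} a cusp singularity is smoothable whenever its dual cycle is an anticanonical divisor on a rational surface. Its multiplicity is the length of the dual cycle once this is at least three. Negative definite anticanonical cycles of any such length are obtained by blowing up sufficiently many points on each boundary component of a smooth toric surface. So smoothable cusps have unbounded multiplicity. Among klt singularities the same is true of the Wahl singularities $\frac{1}{k^2} (1, k-1)$, which have $\QQ$-Gorenstein smoothings and multiplicity $k + 2$.

\end{eg}

For a cusp Lemma~\ref{Model} still produces a Fano variety $S$, but the boundary on $S$ has many lc places and Lemma~\ref{Gap} no longer applies. It would be interesting to know whether the multiplicity of a smoothable isolated log canonical singularity which is not klt can be bounded in terms of the dimension and the number of exceptional divisors in a dlt modification. Theorem~\ref{SimpleBounded} is the case of one divisor.

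\begin{thebibliography}{99}

\bibitem{ABB} K.~Ascher, D.~Bejleri, H.~Blum, K.~DeVleming, G.~Inchiostro, Y.~Liu, and X.~Wang. Moduli of boundary polarized Calabi-Yau pairs. arXiv:2307.06522.

\bibitem{BhattDeJong} B.~Bhatt and A.~J. de~Jong. Lefschetz for local Picard groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 47, 2014.

\bibitem{Complements} C.~Birkar. Anti-pluricanonical systems on Fano varieties. \emph{Ann. of Math.}, 190, 2019.

\bibitem{BAB} C.~Birkar. Singularities of linear systems and boundedness of Fano varieties. \emph{Ann. of Math.}, 193, 2021.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~D. Hacon, and J.~McKernan. Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.}, 23, 2010.

\bibitem{CoughlanSano} S.~Coughlan and T.~Sano. Smoothing cones over K3 surfaces. \emph{\'Epijournal G\'eom. Alg\'ebrique}, 2, 2018.

\bibitem{Elkik} R.~Elkik. Solutions d'\'equations \`a coefficients dans un anneau hens\'elien. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 6, 1973.

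\bibitem{GHK} M.~Gross, P.~Hacking, and S.~Keel. Mirror symmetry for log Calabi-Yau surfaces I. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 122, 2015.

\bibitem{HMX} C.~D. Hacon, J.~McKernan, and C.~Xu. ACC for log canonical thresholds. \emph{Ann. of Math.}, 180, 2014.

\bibitem{HaimanSturmfels} M.~Haiman and B.~Sturmfels. Multigraded Hilbert schemes. \emph{J. Algebraic Geom.}, 13, 2004.

\bibitem{HLM} J.~Han, J.~Liu, and J.~Moraga. Bounded deformations of $(\epsilon, \delta)$-log canonical singularities. \emph{J. Math. Sci. Univ. Tokyo}, 27, 2020.

\bibitem{IshiiProkhorov} S.~Ishii and Y.~Prokhorov. Hypersurface exceptional singularities. \emph{Internat. J. Math.}, 12, 2001.

\bibitem{IshiiWatanabe} S.~Ishii and K.~Watanabe. A geometric characterization of a simple K3-singularity. \emph{Tohoku Math. J.}, 44, 1992.

\bibitem{JZZ} C.~Jiang, T.~Zhang, and Y.~Zou. A canonical Fano threefold has degree $\leq 72$. Preprint, 2025.

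\bibitem{Kawakita} M.~Kawakita. Inversion of adjunction on log canonicity. \emph{Invent. Math.}, 167, 2007.

\bibitem{KollarBPF} J.~Koll\'ar. Effective base point freeness. \emph{Math. Ann.}, 296, 1993.

\bibitem{KollarSing} J.~Koll\'ar. \emph{Singularities of the minimal model program}. Cambridge University Press, 2013.

\bibitem{KollarMatsusaka} J.~Koll\'ar and T.~Matsusaka. Riemann-Roch type inequalities. \emph{Amer. J. Math.}, 105, 1983.

\bibitem{KM} J.~Koll\'ar and S.~Mori. \emph{Birational geometry of algebraic varieties}. Cambridge University Press, 1998.

\bibitem{Lazarsfeld} R.~Lazarsfeld. \emph{Positivity in algebraic geometry I}. Springer, 2004.

\bibitem{LiXu} C.~Li and C.~Xu. Stability of valuations and Koll\'ar components. \emph{J. Eur. Math. Soc.}, 22, 2020.

\bibitem{LooijengaWahl} E.~Looijenga and J.~Wahl. Quadratic functions and smoothing surface singularities. \emph{Topology}, 25, 1986.

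\bibitem{Pinkham} H.~C. Pinkham. Deformations of algebraic varieties with $G_m$ action. \emph{Ast\'erisque}, 20, 1974.

\bibitem{Pourcin} G.~Pourcin. D\'eformation de singularit\'es isol\'ees. \emph{Ast\'erisque}, 16, 1974.

\bibitem{ProkhorovShokurov} Y.~G. Prokhorov and V.~V. Shokurov. The first main theorem on complements: from global to local. \emph{Izv. Math.}, 65, 2001.

\bibitem{Schlessinger} M.~Schlessinger. On rigid singularities. \emph{Rice Univ. Studies}, 59, 1973.

\bibitem{Shokurov} V.~V. Shokurov. Complements on surfaces. \emph{J. Math. Sci. (New York)}, 102, 2000.

\bibitem{Xu} C.~Xu. Finiteness of algebraic fundamental groups. \emph{Compos. Math.}, 150, 2014.

\bibitem{Yonemura} T.~Yonemura. Hypersurface simple K3 singularities. \emph{Tohoku Math. J.}, 42, 1990.

\end{thebibliography}

\end{document}
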